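# EXPONENTIAL ISOPERIMETRIC INEQUALITIES AND COMBABLE GROUPS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that the Dehn function of a (synchronously) combable group can be exponential, which is the largest growth possible. The Baumslag–Solitar groups, the fundamental groups of all compact 3-manifolds, and Thompson's groups $F$, $T$ and $V$ are shown to be combable. We also construct a nilpotent group that is asynchronously combable but not combable.

**Introduction.**

A *combing* of a finitely generated group assigns to each element a path from the identity, so that the paths to neighbouring elements are uniformly close at every instant. If the paths are only required to be close after reparameterization, the combing is called *asynchronous*. A group with a combing of either kind is finitely presented, its isodiametric function is linear, and its Dehn function is at most exponential [B1], [Ge1]. Combings are therefore a basic source of isoperimetric inequalities. For instance, asynchronous combings supply the upper bounds for the groups $\mathbb Z^c\rtimes\mathbb Z$ out of which Bridson [B3] built the first groups with Dehn functions of fractional degree.

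For asynchronous combings the exponential bound has long been known to be sharp. The Baumslag–Solitar groups have such combings [E+], and so do the 3-manifold groups [B2]. The synchronous case is much less well understood. If the paths are required to be quasigeodesics, as they are in [E+], then the Dehn function is at most quadratic. This excludes $BS(1,2)$ and the lattices in Nil and Sol. Without that requirement, Bridson [B4] constructed a combable group with a cubic Dehn function. As far as I know, no combable group with a larger Dehn function has been found, and no asynchronously combable group has been shown not to be combable. We settle both matters.

**Theorem A.** *There exist combable groups whose Dehn function is $\simeq 2^n$. Indeed, every Baumslag–Solitar group is combable, and so is $\mathbb Z^k\rtimes_A\mathbb Z$ whenever $A$ is diagonalizable over $\mathbb C$.*

We do not choose the paths one at a time. Instead we regard a combing as a deformation from a constant map towards the identity, through coarsely Lipschitz maps with bounded image. Only the Lipschitz constants have to be controlled, because the deformation can be slowed down at will. That reparameterization can produce new combings is the insight of [B4]; here all of the paths are reparameterized by a single clock.

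For Nil the required maps come from contact geometry. This completes the picture in dimension 3.

**Theorem B.** *The fundamental group of every compact 3-manifold is combable.*

The same point of view applies to groups of a quite different nature. In the next theorem the deformation follows the solution of the Chinese rings puzzle.

**Theorem C.** *Thompson's groups $F$, $T$ and $V$ are combable.*

Thus a torsion-free combable group can have infinite cohomological dimension (see [BG]), and a combable group can contain every finite group. It also follows that the isodiametric function of $V$ is linear. (For the Dehn functions of these groups, see [Gu] and [Lo].)

The known necessary conditions for combability are the bounds recalled above and the finiteness property $F_\infty$ [A]. Our last example satisfies all of them.

**Theorem D.** *There is a finitely generated torsion-free nilpotent group of class 2 that is asynchronously combable but not combable.*

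The obstruction is a rigidity property of coarsely Lipschitz maps, in the spirit of Pansu's work [Pa]. If such a map is the identity on a sufficiently large ball, then its image is unbounded.

We make no claim that our combings of Thompson's groups are quasigeodesic or regular, so Theorem C does not decide whether $F$ is automatic. We also leave open whether a combable group can have Dehn function $\simeq n^r$ with $r$ not an integer.

**Section 1: Definitions.**

Dehn functions, isodiametric functions and the relation $\simeq$ are as in [B3]. Let $\Gamma$ be a finitely generated group with a word metric $d$.

*1.1 Definition.* A *combing* of $\Gamma$ is a family of maps $\sigma_g:\mathbb N\to\Gamma$, indexed by $g\in\Gamma$, with the following properties. First, $\sigma_g(0)=1$, $d(\sigma_g(n),\sigma_g(n+1))\le 1$ for all $n$, and $\sigma_g(n)=g$ for all large $n$. Secondly, there is a constant $K$ such that
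$$d(\sigma_g(n),\sigma_h(n))\le K\quad\text{for all } n, \text{ whenever } d(g,h)\le 1.$$
For an *asynchronous* combing, this inequality is required only after $\sigma_g$ and $\sigma_h$ have been precomposed with non-decreasing surjections $\mathbb N\to\mathbb N$, which may depend on $g$ and $h$.

A family of maps between metric spaces is *uniformly coarse* if for each $r$ there is an $r'$ such that every map in the family sends points at distance $\le r$ to points at distance $\le r'$. We write $d_\infty(f,f')=\sup_x d(f(x),f'(x))$. A family of maps depending on a real parameter is called *continuous* if it is continuous with respect to $d_\infty$.

*1.2 Definition.* A *contraction* of a metric space $X$ is a sequence of maps $f_n:X\to X$ such that:

1. the family $(f_n)$ is uniformly coarse;
2. $f_0$ has bounded image;
3. $\sup_n d_\infty(f_n,f_{n+1})<\infty$;
4. there is a constant $K$ such that, on each bounded set, $f_n$ is within $K$ of the identity for all large $n$.

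By (2) and (3), every $f_n$ has bounded image.

**1.3 Lemma.** *Suppose that $\Gamma$ acts properly and cocompactly by isometries on a proper metric space $X$. Then $\Gamma$ is combable if and only if $X$ has a contraction.*

*Proof.* An orbit map $\Gamma\to X$ is a coarse equivalence, so contractions can be transferred between $X$ and $\Gamma$. We may therefore assume that $X=\Gamma$. A combing gives the contraction $f_n(g)=\sigma_g(n)$.

Conversely, suppose that a contraction is given. Insert the constant map $1$ at the start. For each $g$, redefine $f_n(g)$ to be $g$ from the time after which it stays within $K$ of $g$. Conditions (1) and (3) persist. By (3) there is a fixed $m$ such that $f_n(g)$ can always be joined to $f_{n+1}(g)$ in exactly $m$ steps, pauses being allowed. The resulting paths form a combing, by (1). □

In particular, a group is combable if it has a combable subgroup of finite index.

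*1.4 Remark.* Suppose that $(f_s)_{s\ge0}$ is a continuous family satisfying (1), (2) and (4). By uniform continuity on compact intervals, we can choose $0=s_0<s_1<\cdots$ tending to infinity with $d_\infty(f_{s_n},f_{s_{n+1}})\le1$. This gives a contraction.

**Section 2: The proof of Theorem A.**

If $A\in SL(2,\mathbb Z)$ is hyperbolic, then the Dehn function of $\mathbb Z^2\rtimes_A\mathbb Z$ is exponential [E+, Chapter 8]. So is that of $BS(m,n)$ when $|m|\ne|n|$ [Ge2]. Theorem A therefore follows from Propositions 2.1 and 2.3.

**2.1 Proposition.** *If $A\in GL(k,\mathbb Z)$ is diagonalizable over $\mathbb C$, then $\mathbb Z^k\rtimes_A\mathbb Z$ is combable.*

*Proof.* Write $\mathbb R^k=E_1\oplus\cdots\oplus E_l$, and choose Euclidean norms so that $A$ acts on $E_i$ as $e^{\chi_i}$ times an isometry. The group acts properly and cocompactly by isometries on $\mathbb R^k\times\mathbb R$ with the metric
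$$dt^2+\sum_i e^{-2\chi_it}|dx_i|^2 .$$
Given $s\ge 0$, let $c_i$ be the nearest-point retraction of $E_i$ onto the ball of radius $e^{|\chi_i|s}$ about $0$. (If $\chi_i=0$, use radius $s$.) Let $\tau$ be the point of $[-s,s]$ nearest to $t$, and put
$$f_s(x_1,\dots,x_l,t)=(c_1(x_1),\dots,c_l(x_l),\tau).$$
For $s$ in a bounded interval, these maps take values in a fixed compact set, and their coordinates are uniformly Lipschitz functions of $s$. So the family is continuous. Conditions 1.2(2) and 1.2(4) are clear.

It remains to check 1.2(1). If $(x,t)$ and $(x',t')$ are at distance at most 1, then $|\tau-\tau'|\le1$ and $|x_i-x_i'|\le Ce^{\chi_it}$, with $C$ depending only on the $\chi_i$. We must bound
$$e^{-\chi_i\tau}\,|c_i(x_i)-c_i(x_i')|.$$
If $\chi_it\le\chi_i\tau$, this is at most $C$. Otherwise $\chi_i\ne0$ and $\chi_i\tau=|\chi_i|s$, so it is at most 2. □

For Baumslag–Solitar groups we must also move a map from one sheet of the model space to another. We use the upper half-plane model of $\mathbb H^2$, with height function $h(x,y)=\log y$.

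**2.2 Lemma.** *Let $\mathfrak h=\{h\ge h_0\}$ be a horoball and let $R\subset\mathfrak h$ be compact. Let $\iota,\iota':\mathfrak h\to X$ be $L$-Lipschitz maps that agree on $\partial\mathfrak h$. Then $\iota|_R$ is joined to $\iota'|_R$ by a continuous family of $2L$-Lipschitz maps, all of which agree with $\iota$ on $R\cap\partial \mathfrak h$.*

*Proof.* For $o\in\partial\mathfrak h$ and $\lambda\in[0,1]$, let $P_{o,\lambda}$ move each $p\in\mathfrak h$ a distance $\lambda(h(p)-h_0)$ along the geodesic from $p$ to $o$. This map fixes $\partial\mathfrak h$, and it takes values in $\mathfrak h$ because horoballs are convex. Moving two points the same distance towards $o$ does not increase the distance between them, so $P_{o,\lambda}$ is 2-Lipschitz.

The map $P_{o,1}$ collapses the vertical ray above $o$ to the point $o$. We may therefore define $G_o$ to be $\iota'P_{o,1}$ to the left of this ray and $\iota P_{o,1}$ to the right of it. This map is $2L$-Lipschitz.

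Start with $o$ to the left of $R$, and deform $\iota$ through the maps $\iota P_{o,\lambda}$ to $G_o$. Then slide $o$ until it is to the right of $R$. Finally, deform $G_o$ through the maps $\iota'P_{o,\lambda}$ to $\iota'$. On $R$ these deformations fit together, and they are continuous by compactness. □

**2.3 Proposition.** *Every Baumslag–Solitar group $BS(m,n)$ is combable.*

*Proof.* If $|m|=|n|$ the group is automatic [E+], so assume that $|m|<|n|$. We recall the standard model space (see [W]). Give each edge of the Bass–Serre tree $\mathcal T$ length $\ell=\log|n/m|$. There is a height function $h:\mathcal T\to\mathbb R$ that is isometric on each edge, and an ascending ray issues from every point. The group acts properly and cocompactly by isometries on
$$X=\{(p,v)\in\mathbb H^2\times\mathcal T: h(p)=h(v)\},$$
which we metrize by the sum of the two distances. We write points of $X$ as $(x,v)$, where $x$ is the horizontal coordinate of $p$. An ascending ray $a$ issuing from $b\in\mathcal T$ determines a 2-Lipschitz map $\iota_a$ from the horoball $\{h\ge h(b)\}$ onto the part of $X$ lying over $a$.

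Consider the following data:

- a compact subtree $S\subset\mathcal T$, which may end in the middle of an edge;
- a number $H\ge\max_S h$;
- for each component $C$ of $\mathcal T\smallsetminus S$, an ascending ray $a_C$ issuing from the point $b_C\in S$ at which $C$ is attached.

Let $c$ be the nearest-point retraction of $\mathbb R$ onto $[-e^H,e^H]$. We define $f:X\to X$ as follows. Over $S$, put $f(x,v)=(c(x),v)$. Over $\overline C$, put $f=\iota_{a_C}\kappa_C$, where $\kappa_C(x,v)=(c(x),e^\tau)$ and $\tau$ is the point of $[h(b_C),H]$ nearest to $h(v)$. The two definitions agree over $b_C$.

Each $\kappa_C$ has relatively compact image, and the maps $\kappa_C$ are uniformly coarse by the calculation in 2.1. Two points of $X$ at bounded distance are joined by a horizontal segment of bounded length, followed by a path with $x$ constant that covers a geodesic of $\mathcal T$. This geodesic meets at most two of the components $C$. Hence the maps $f$ are uniformly coarse, independently of the data. This remains true if $\iota_{a_C}$ is replaced by any of the maps supplied by Lemma 2.2.

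We can change the data in three ways, each of which is realized by a continuous, uniformly coarse family.

(i) We can increase $H$.

(ii) We can replace one ray $a_C$ by any other ascending ray from $b_C$. This is done by Lemma 2.2, and affects only points over $C$.

(iii) If $S$ is a union of edges, we can extend it along an adjacent edge $[b_C,u]\subset\overline C$, by sliding $b_C$ to $u$. If the edge ascends, we first use (ii) to arrange that $a_C$ begins with it, and then shorten $a_C$ as $b_C$ moves. If the edge descends, we prolong $a_C$ backwards as $b_C$ moves. When $b_C$ reaches $u$, the new components all inherit the same ray.

Start with $S$ a vertex. Alternately increase $H$ by $\ell$ and add an edge, in such a way that $S$ exhausts $\mathcal T$. A point $(x,v)$ is fixed by all of the maps from the time at which $v\in S$ and $|x|\le e^H$. Now apply 1.3 and 1.4. □

**Section 3: The Heisenberg group and 3-manifolds.**

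We realize the Heisenberg group as $\mathcal N=\mathbb C\times\mathbb R$, with left-invariant contact form
$$\alpha=dz+\operatorname{Im}(\bar w\,dw).$$
Vectors in $\ker\alpha$ have length $|dw|$, and $\mathcal N$ carries the resulting Carnot–Carathéodory metric. The dilation $\delta_s(w,z)=(sw,s^2z)$ multiplies distances by $s$. Put $\|(w,z)\|=(|w|^4+z^2)^{1/4}$ and $B_r=\{g:\|g\|\le r\}$.

A smooth map $f$ is *contact* if its derivative preserves $\ker\alpha$. We write $|Df|$ for the norm of the derivative on $\ker\alpha$. If $|Df|\le L$ everywhere, then $f$ is $L$-Lipschitz.

**3.1 Proposition.** *Every lattice in $\mathcal N$ is combable.*

*Proof.*

**Step 1:** *A contact map with bounded image.*

The following is a variant of the twisting maps used in [EKP]:
$$W(w,z)=\left(\frac{e^{-i\arctan z}\,w}{\sqrt{1+z^2+|w|^2}},\ \arctan z\right).$$
Its image is bounded. With $\Delta=1+z^2+|w|^2$ we have
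$$W^*\alpha=\frac{dz}{1+z^2}+\frac1\Delta\left(\operatorname{Im}(\bar w\,dw)-\frac{|w|^2dz}{1+z^2}\right)=\frac{\alpha}{\Delta},$$
so $W$ is contact. A unit vector in $\ker\alpha$ has $|dz|\le|w|$, and hence
$$|DW|\le |w|+\Delta^{-1/2}+|w|^2(|z|+1)\Delta^{-3/2}\le|w|+3 .$$
Put $W_s=\delta_sW\delta_{1/s}$. Then $|DW_s|(g)\le\|g\|+3$ for $s\ge1$, and $W_s$ tends to the identity uniformly on bounded sets as $s\to\infty$.

The coordinates of $W\delta_b(w,z)$ have derivatives with respect to $\log b$ that are bounded independently of $w$ and $z$. Consequently the maps $\delta_aW\delta_b$ depend continuously on $a,b>0$.

**Step 2:** *Compensating for the growth of $|DW|$.*

A contact vector field $\xi$ is determined locally by the function $\alpha(\xi)$, which may be prescribed arbitrarily. So there is a contact vector field that vanishes on $B_1$ and agrees outside $B_2$ with the generator of the flow $\delta_{4^{-t}}$. Let $\Phi^t$, for $0\le t\le1$, be its flow. Then:

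- $\Phi^t$ is the identity on $B_1$, and equals $\delta_{4^{-t}}$ where $\|g\|\ge8$;
- $\|\Phi^t(g)\|\le\max(2,\|g\|)$;
- $|D\Phi^t|$ is bounded, uniformly in $t$.

Put $\Phi_j=\delta_{8^j}\Phi^1\delta_{8^{-j}}$ and
$$\Psi=\Phi_1\circ\Phi_2\circ\Phi_3\circ\cdots .$$
On each bounded set all but finitely many factors are the identity, so $\Psi$ is a smooth contact map. It is the identity on $B_8$. If $k\ge1$ and $8^k\le\|g\|\le8^{k+1}$, then $\Psi(g)=\delta_{4^{1-k}}\Phi_k(g)$. On this shell, therefore,
$$\|\Psi(g)\|\le C2^k\qquad\text{and}\qquad|D\Psi|(g)\le C4^{-k}.\tag{1}$$

**Step 3:** *The contraction.*

For $0\le t\le1$, put
$$G_t=W_{8^t}\circ\Phi^{1-t}\circ\Psi .$$
By (1) and the chain rule, $|DG_t|$ is bounded uniformly in $t$. The family $W_{8^t}\Phi^{1-t}$ is continuous on $B_8$ by compactness, and off $B_8$ by the last sentence of Step 1. So the family $G_t$ is continuous.

Since $\delta_8\,\Phi^1\Psi\,\delta_{1/8}=\Psi$, we have $G_1=\delta_8G_0\delta_{1/8}$. Hence the formula
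$$f_{j+t}=\delta_{8^j}\,G_t\,\delta_{8^{-j}}\qquad(j\in\mathbb N,\ 0\le t\le1)$$
defines a continuous family of uniformly Lipschitz maps. The image of $f_0$ is bounded. On any bounded set, $f_s=W_{8^s}$ for all large $s$, so 1.2(4) holds. Now apply 1.3 and 1.4. □

**Proof of Theorem B.** A free product of two combable groups is combable. Indeed, to reach an element, follow in turn the combing paths of the syllables of its normal form. Neighbouring elements differ only in the last syllable, which both paths begin at the same time.

After passing to a double cover we may assume that the manifold is orientable, and by the preceding paragraph we may assume that it is prime. By geometrization (see [AFW]) and [E+, Theorem 12.4.7], its fundamental group is then automatic, hence combable, unless the manifold is closed and modelled on Nil or Sol. In these two cases a subgroup of finite index is covered by 3.1 or 2.1. □

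**Section 4: Thompson's groups.**

Recall that $V$ is the group of homeomorphisms of $\{0,1\}^{\mathbb N}$ obtained by partitioning this set into finitely many cones and replacing the prefix on each. The subgroups $F$ and $T$ consist of the elements that preserve the lexicographic order and the associated cyclic order, respectively. All three groups are finitely generated [CFP]. Let $G$ be one of them.

**Trees.** Let $D$ be a finite set of binary words whose cones partition $\{0,1\}^{\mathbb N}$. A *tree on $D$* is a finite rooted planar binary tree whose leaves are labelled bijectively by $D$. It represents the element of $V$ that replaces the address of each leaf by its label. We call it *admissible* if this element lies in $G$. The distance between admissible trees is their distance in $G$.

We write $(X,Y)$ for the tree with left subtree $X$ and right subtree $Y$, with the convention that $(X,\emptyset)=(\emptyset,X)=X$. A set of leaves determines a smaller tree, obtained by taking their span and suppressing vertices with one child. In this way a leaf $p$ of $X$ gives trees $X_{<p}$, $X_{>p}$ and $X-p$. They are formed from the leaves to the left of $p$, the leaves to its right, and all leaves other than $p$.

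Two trees are *$k$-close* if both can be assembled, by the operation $(\ ,\ )$, from the same collection of at most $k$ trees, called the *pieces*. Only finitely many elements of $V$ are defined using at most $k$ cones. So the distance between $k$-close admissible trees is bounded in terms of $k$ alone.

The key step brings a leaf near the root without losing track of what happens there. Put
$$S_pX=(X_{<p},(p,X_{>p})).$$

**4.1 Lemma.** *For each $D$ and $p\in D$ there is a sequence of maps $\Sigma_0=\mathrm{id},\Sigma_1,\dots,\Sigma_r=S_p$ on the set of trees on $D$, each preserving the left-to-right order of the leaves, such that:*

1. *if $X$ and $Y$ are $k$-close, then $\Sigma_tX$ and $\Sigma_tY$ are $(k+2)$-close;*
2. *$\Sigma_tX$ and $\Sigma_{t+1}X$ are 6-close;*
3. *if $p$ has depth $m$ in $X$, then $\Sigma_tX$ is $(m+1)$-close to $X$, with $p$ as one of the pieces.*

*Proof.* Let $n=|D|$. Given $X$, let $A_1,\dots,A_m$ be the subtrees that hang from the path joining $p$ to the root, numbered from $p$ upwards. Each hangs on the left or on the right, and $m<n$.

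For $J\subseteq\{1,\dots,n\}$ we define $\Sigma_JX$ by the following procedure. Begin with the triple $(L,M,R)=(\emptyset,p,\emptyset)$. For $i=1,\dots,m$, carry out these two operations.

(a) If $i\in J$, replace the triple by $\big(\emptyset,\ (L,(M,R)),\ \emptyset\big)$.

(b) If $J$ has no element $\le i$, replace $M$ by $(A_i,M)$ or $(M,A_i)$, according to the side on which $A_i$ hangs. Otherwise replace $L$ by $(A_i,L)$ if $A_i$ hangs on the left, and $R$ by $(R,A_i)$ if it hangs on the right.

At the end, put $\Sigma_JX=(L,(M,R))$. The order of the leaves is preserved, $\Sigma_\emptyset=\mathrm{id}$, and $\Sigma_{\{1\}}=S_p$. No operation takes a tree apart, so (3) holds for every $\Sigma_J$.

Suppose that $X$ and $Y$ are $k$-close, and that $p$ has depth $m'$ in the piece containing it. After $m'$ rounds the triples for $X$ and $Y$ are equal. Both outputs are assembled from the three trees in this triple and the remaining pieces. Thus (1) holds for every $\Sigma_J$.

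Call the insertion or deletion of $j$ a *move* if either $j=n$ or $J\cap\{j+1,\dots,n\}=\{j+1\}$. Suppose that $J$ and $J'$ differ by such a move. If $m<j$, then $\Sigma_JX=\Sigma_{J'}X$. Otherwise the two triples agree after $j-1$ rounds. Moreover, rounds $j+1,\dots,m$, if there are any, start with $L$ and $R$ empty and build the same trees $L$ and $R$ in both cases. So both outputs are assembled from the common triple, $A_j$ and these two trees. Hence they are 6-close.

These are the moves of the Chinese rings puzzle, and they connect any two subsets. Indeed, by downward induction on $j$, moves at positions $\ge j$ can change $J\cap\{j,\dots,n\}$ arbitrarily: to change position $j<n$, first bring $J\cap\{j+1,\dots,n\}$ to $\{j+1\}$. A sequence of moves from $\emptyset$ to $\{1\}$ gives the required maps. □

Now suppose that $D$ contains words $q=w0$ and $p=w1$. Let $X^-$ be the tree obtained from $X-p$ by replacing the leaf $q$ with $(q,p)$. If $X$ is admissible then so is $X^-$, and the map $X\mapsto X^-$ preserves $k$-closeness. We call $X$ *settled* if $X^-=X$.

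**4.2 Lemma.** *There is a sequence of maps $\Theta_0,\dots,\Theta_r$ on the set of admissible trees on $D$, with $\Theta_0X=X^-$ and $\Theta_rX=X$, such that:*

1. *if $X$ and $Y$ are $k$-close, then $d(\Theta_tX,\Theta_tY)\le C(k)$;*
2. *$d(\Theta_tX,\Theta_{t+1}X)\le C$;*
3. *if $X$ is settled, then $\Theta_tX=X$ for all $t$.*

*The constants do not depend on $D$ or $w$.*

*Proof.* We first construct maps $H_t$ that satisfy (1) and (2).

Suppose that $G=V$. Use Lemma 4.1 to pass from $X$ to $S_pX$, which is 3-close to $(S_pX-p,\,p)$. Then run backwards through the trees $(\Sigma_tX-p,\,p)$ to reach $(X-p,\,p)$. Applied to $X^-$, the same procedure ends at the same tree.

Suppose that $G=F$ or $T$. Use Lemma 4.1 twice, to pass from $X$ to $S_qS_pX$, and do the same for $X^-$. If $q$ is immediately to the left of $p$ in $X$, then both procedures end at $(X_{<q},(q,(p,X_{>p})))$. Otherwise $G=T$, the first leaf of $X$ is $p$ and the last is $q$. In that case both final trees are assembled from $p$, $q$ and $X-p-q$, so they are 3-close.

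In each case, the procedure for $X^-$ followed by the reverse of the procedure for $X$ gives the sequence $H_t$. These maps preserve admissibility and send $k$-close trees to $(k+4)$-close trees. Moreover $H_tX$ and $H_{t+1}X$ are always 7-close.

Suppose that $p$ and $q$ have depth at most $k$ in $Y$. Then $Y$ and $Y^-$ are $(2k+2)$-close, and $p$ and $q$ have depth at most $k+3$ in $Y^-$, $S_pY$ and $S_pY^-$. By 4.1(3), it follows that
$$d(H_tY,Y)\le C'(k)\quad\text{for all }t.\tag{2}$$

Define $\Theta_tX=X$ if $X$ is settled, and $\Theta_tX=H_tX$ otherwise. Only (1) needs checking, and only when $X$ is settled and $Y$ is not. In that case the subtree $(q,p)$ of $X$ is not contained in one of the common pieces. So $p$ and $q$ are themselves pieces, and they have depth less than $k$ in $Y$. Inequality (2) now gives the required bound. □

**Proof of Theorem C.** Given $g\in G$ and $D$, consider the points $g^{-1}(w000\cdots)$ with $w\in D$. These are ends of the infinite binary tree. Let $r_D(g)$ be the finite tree that records how they branch from one another, with leaves labelled by the corresponding words $w$. It is admissible.

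Choose $k$ so that each generator of $G$ is defined using at most $k$ cones. If $s$ is a generator, then $s^{-1}$ moves each of its cones rigidly. Hence $r_D(gs)$ and $r_D(g)$ are $k$-close, for every $D$.

Let $D_0$ consist of the empty word. Obtain $D_{n+1}$ from $D_n$ by replacing a shortest word $w$ with $q=w0$ and $p=w1$. Then $r_{D_{n+1}}(g)^-$ and $r_{D_n}(g)$ represent the same element of $G$. So the maps $\Theta_t\circ r_{D_{n+1}}:G\to G$ lead from $r_{D_n}$ to $r_{D_{n+1}}$.

Concatenate these sequences for $n=0,1,2,\dots$. The first map is constant, and 1.2(1) and 1.2(3) hold by Lemma 4.2. For fixed $g$ and large $n$, the map $g^{-1}$ is a prefix replacement on every cone of $D_n$. The tree $r_{D_{n+1}}(g)$ is then settled and represents $g$. By 4.2(3), all subsequent maps fix $g$. Thus we have a contraction of $G$. □

**Section 5: A nilpotent group that is not combable.**

Subdivide the six edges of the complete graph on four vertices into paths of lengths $3,4,\dots,8$. The resulting graph $\Lambda$ has 31 vertices, each of valence 2 or 3. It has no cycle of length less than 12, and no non-trivial automorphism.

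Let $U$ be the real vector space with a generator $e_i$ for each vertex of $\Lambda$ and the single relation $\sum e_i=0$. Any 30 of the $e_i$ are independent. Let $Z$ be the quotient of $\bigwedge^2U$ by the span of the elements $e_i\wedge e_j$ with $ij$ an edge, and let $[\ ,\ ]:U\times U\to Z$ be the natural map. Define $N=U\times Z$, with product
$$(u,z)(u',z')=\big(u+u',\ z+z'+\tfrac12[u,u']\big).$$
The structure constants are rational, so $N$ contains a cocompact lattice $\Gamma$. This is the group of Theorem D.

Fix an inner product on $U$, and give $N$ the Carnot–Carathéodory metric $d$. The projection $\pi:N\to U$ is 1-Lipschitz, and the $Z$-coordinate of $g$ is $O(d(1,g)^2)$. We write $X_u$ for the left-invariant vector field determined by $u\in U$. The dilation $\delta_s(u,z)=(su,s^2z)$ multiplies distances by $s$. So, as Pittet observed [Pi], discretizing the curves $s\mapsto\delta_s(g)$, $0\le s\le1$, gives an asynchronous combing of $\Gamma$.

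By Lemma 1.3, it remains to prove that $N$ has no contraction.

**5.1 Lemma.**

1. *No non-zero vector of $U$ commutes with all of $U$.*
2. *Let $A:U\to U$ and $A_Z:Z\to Z$ be linear maps with $A_Z[u,u']=[Au,Au']$. Then either $A$ is a non-zero scalar, or both $A$ and $A_Z$ are singular.*
3. *If $B:U\to U$ is linear and $[Be_i,e_j]+[e_i,Be_j]=0$ for every edge $ij$, then $B$ is a scalar.*

*Proof.* We first find the *commuting planes*, that is, the planes in $U$ on which the bracket vanishes. If $u,u'$ span such a plane, then $u\wedge u'$ is the image of a bivector $\kappa=\sum c_{ij}\,e_i\wedge e_j\in\bigwedge^2\mathbb R^{31}$ supported on the edges of $\Lambda$. Factoring out a line lowers the rank of a bivector by at most 2, so $\kappa$ has rank at most 4.

Any six vertices of $\Lambda$ span a forest, and a forest has at most one perfect matching. So three disjoint edges in the support of $\kappa$ would give a non-zero $6\times6$ Pfaffian, which is impossible. Hence some four vertices meet every edge of the support, and the support has at most 16 vertices. These are independent in $U$, so $\kappa$ has rank 2. The same Pfaffian argument now shows that the support has no two disjoint edges. It is therefore a star.

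Thus the commuting planes are those that, for some $j$, contain $e_j$ and lie in the span $U_j$ of $e_j$ and its neighbours. If $j$ and $k$ are adjacent, then $U_j\cap U_k=\langle e_j,e_k\rangle$. For other distinct $j$ and $k$, this intersection is zero or a line $\mathbb Re_i$. It follows that a vector lying on none of the lines $\mathbb Re_i$ belongs to at most one commuting plane. On the other hand, $e_j$ belongs to at least two, all contained in $U_j$. This proves (1).

In (2), suppose first that $A$ is invertible. It permutes the commuting planes, so it permutes the lines $\mathbb Re_i$ and induces an automorphism of $\Lambda$. Hence every $e_i$ is an eigenvector. The relation $\sum e_i=0$ forces the eigenvalues to be equal. If instead $Au=0$ with $u\neq0$, then (1) gives a non-zero element $[u,u']$ in the kernel of $A_Z$.

For (3), note that $\exp(tB)$ preserves the kernel of $\bigwedge^2U\to Z$ for all $t$, and apply (2). □

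A *rectangle* is a loop in $N$ that follows the flows of $X_{e_i},X_{e_j},-X_{e_i},-X_{e_j}$ for times $a,b,a,b$, where $ij$ is an edge. A map $N\to U$ is a *homothety* if it has the form $\lambda\pi+c$, with $\lambda\in\mathbb R$ and $c\in U$.

**5.2 Lemma.** *Let $v:N\to U$ be continuous. If $\oint_\gamma[v,d\pi]=0$ for every rectangle $\gamma$, then $v$ is a homothety. The same conclusion holds if $v$ is Lipschitz and the linear map $u\mapsto X_uv$ is a scalar almost everywhere.*

*Proof.* Both hypotheses are preserved by averaging the left translates of $v$, and a limit of homotheties is a homothety. So we may assume that $v$ is smooth.

Under the first hypothesis, Stokes' theorem gives $[X_{e_i}v,e_j]+[e_i,X_{e_j}v]=0$ for every edge $ij$. By 5.1(3), in either case $X_uv=\lambda u$ for some smooth function $\lambda$. If $ij$ is an edge, then $X_{e_i}$ and $X_{e_j}$ commute, so $(X_{e_i}\lambda)e_j=(X_{e_j}\lambda)e_i$. Hence $X_{e_i}\lambda=0$ for all $i$. These vector fields generate the Lie algebra, so $\lambda$ is constant, and then so is $v-\lambda\pi$. □

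We need three facts about a Lipschitz map $\varphi:N\to N$.

- At almost every point, $\varphi$ has a Pansu differential. This is a pair $(A,A_Z)$ as in 5.1(2), with $X_u(\pi\varphi)=Au$ [Pa].
- If the differential is singular almost everywhere, then $\varphi(N)$ has measure zero. This follows from the area formula [Ma].
- For each $u\in U$, the horizontal vector field with coefficients $\det(A_Z)\operatorname{adj}(A)u$ is divergence-free in the sense of distributions, where $\operatorname{adj}$ denotes the adjugate. This is the Piola identity for Carnot groups [Vo]. It is also the case of the pullback theorem of [KMX] in which one pulls back the contraction of the volume form with $X_u$.

**5.3 Lemma.** *For each $L$ there is an $\varepsilon_0>0$ with the following property. Suppose that $\varphi:N\to N$ is $L$-Lipschitz, that $\varphi(1)=1$, and that $|\pi\varphi-\mu\pi|\le\varepsilon_0$ on the unit ball for some $\mu\in[\frac12,\frac32]$. Then $\pi\varphi$ is a homothety.*

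*Proof.* Let $\varphi$ be any Lipschitz map, and let $Q=\dim U+2\dim Z$. By 5.1(2), the vector field in the Piola identity is $\psi X_u$. Here $\psi=\lambda^{Q-1}$ at points where $A$ is a non-zero scalar $\lambda$, and $\psi=0$ elsewhere. Thus $X_u\psi=0$ for all $u$, so $\psi$ is constant. If $\psi\ne0$, then $\pi\varphi$ is a homothety by 5.2. If $\psi=0$, then $\varphi(N)$ has measure zero.

If the lemma were false, there would be maps $\varphi_n$ with images of measure zero converging locally uniformly to a Lipschitz map $\varphi$, with $\varphi(1)=1$ and $\pi\varphi=\mu\pi$ on the unit ball for some $\mu\geq\frac12$. A horizontal curve is determined by its initial point and its projection to $U$, so $\varphi=\delta_\mu$ on the unit ball. By degree theory, the image of $\varphi_n$ then contains a neighbourhood of $1$ for large $n$. This is a contradiction. □

Lemma 5.3 does not by itself exclude a contraction. A coarsely Lipschitz map might resemble a dilation at every scale, with a factor that drifts slowly from 1 to 0. We shall show that the total drift is small. The method is a blow-up argument of the kind familiar from regularity theory.

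**5.4 Proposition.** *$N$ has no contraction.*

*Proof.* Suppose that $(f_n)$ is a contraction. Since $N$ is geodesic, there is a constant $L$ such that every $f=f_n$ satisfies
$$d(f(x),f(y))\le L\,(d(x,y)+1).\tag{3}$$

We keep track of positions and scales with the combinatorial horoball $\mathcal H$ of [GM]. Its vertices are the pairs $(x,j)\in N\times\mathbb N$, and $j$ is called the *level*. Vertical edges join $(x,j)$ to $(x,j+1)$. Horizontal edges join $(x,j)$ to $(y,j)$ when $d(x,y)\le2^j$. We write $\rho$ for the graph metric.

For a map $f$ satisfying (3) and a vertex $p=(x,j)$, define the rescaled map
$$f^p(y)=\delta_{2^{-j}}\big(f(x)^{-1}f(x\,\delta_{2^j}(y))\big).$$
It fixes $1$ and satisfies $d(f^p(y),f^p(y'))\le L(d(y,y')+2^{-j})$. Fix a unit vector $e\in U$, and define the *slope* and the *excess* of $f$ at $p$ by
$$\mu(p)=\langle\pi f^p(e,0),\,e\rangle,\qquad E(p)=\sup_{d(1,y)\le4}|\pi f^p(y)-\mu(p)\pi(y)| .$$
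Both are bounded in terms of $L$. If $p'$ is adjacent to $p$, the two points used to compute $\mu(p')$ lie in the ball used to compute $E(p)$. Therefore
$$|\mu(p)-\mu(p')|\le4E(p).\tag{4}$$

**Step 1:** *Small excess propagates.*

We claim that for each $\varepsilon>0$ there is a level $j(\varepsilon)$ with the following property. If $p$ has level at least $j(\varepsilon)$, $|\mu(p)-1|\le\frac12$ and $E(p)\le\varepsilon_0$, then $E\le\varepsilon$ at $p$ and at all of its neighbours.

If not, take counterexamples with levels tending to infinity. A subsequence of the maps $f^p$ converges locally uniformly to a map $\varphi$ satisfying the hypotheses of 5.3. Then $\pi\varphi$ is a homothety. So the excess tends to zero at $p$, and uniformly at its neighbours. This proves the claim.

By 1.2(4) we can choose $j_n\to\infty$ so that, for all large $n$, the map $f_n$ is within $K$ of the identity on the ball of radius $2^{j_n+2}$ about $1$. From now on $\mu$ and $E$ refer to $f_n$. For $p_n=(1,j_n)$ we have $\mu(p_n)\to1$ and $E(p_n)\to0$.

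Call a vertex of level at least $j_n$ *good* if $|\mu-1|\le\frac12$, and *bad* otherwise. Let $\Omega_n$ be the component of $p_n$ in the subgraph spanned by the good vertices. By the claim and induction along paths,
$$\sup_{\Omega_n}E\to0.\tag{5}$$

Since $f_n$ has bounded image, all vertices of sufficiently high level are bad. Let $h(p)$ be the distance from $p$ to the set of vertices outside $\Omega_n$. For $p\in\Omega_n$ of level $j$ we have $h(p)\le j-j_n+1$. So $h$ is bounded on $\Omega_n$, and
$$M_n=\sup_{p\in\Omega_n}2^{h(p)/2}E(p)$$
is finite.

**Step 2:** *The numbers $M_n$ tend to zero.*

Suppose that $M_n\ge s>0$ along a subsequence. In this step, constants may depend on $s$ but not on $n$. Choose $q_n=(x_n,k_n)\in\Omega_n$ with $2^{h(q_n)/2}E(q_n)\ge M_n/2$, and put $\eta_n=E(q_n)$. By (5), $\eta_n\to0$. Since $h(q_n)\le k_n$, we also have
$$2^{-k_n}\le C\eta_n^2.\tag{6}$$

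We claim that every vertex $p$ of $\mathcal H$ satisfies
$$E(p)\le C\eta_n\,2^{\rho(p,q_n)/2}.\tag{7}$$
For $p\in\Omega_n$, this holds because $E(p)\le2^{-h(p)/2}M_n$ and $h$ is 1-Lipschitz. For $p\notin\Omega_n$ we have $\rho(p,q_n)\ge h(q_n)$, so $\eta_n2^{\rho(p,q_n)/2}\ge s/2$. In this case (7) holds because $E$ is bounded.

Put $\varphi_n=f_n^{q_n}$ and $\mu_n=\mu(q_n)\in[\frac12,\frac32]$. Define $v_n:N\to U$ by
$$\pi\varphi_n=\mu_n\pi+\eta_nv_n .$$
Then
$$v_n(1)=0,\qquad\langle v_n(e,0),e\rangle=0,\qquad\sup_{d(1,y)\le4}|v_n(y)|=1.\tag{8}$$

Let $y$ range over a fixed bounded set, and let $0\le i\le k_n$. The vertex $p=(x_n\delta_{2^{k_n}}(y),\,k_n-i)$ is at distance at most $i+C$ from $q_n$. By (7) and (4), both $E(p)$ and $|\mu(p)-\mu_n|$ are at most $C\eta_n2^{i/2}$. Hence $|v_n(y)-v_n(y')|\le C2^{-i/2}$ whenever $d(y,y')\le2^{-i}$. In other words,
$$|v_n(y)-v_n(y')|\le C\max\{d(y,y'),\,2^{-k_n}\}^{1/2}\quad\text{if }d(y,y')\le1.\tag{9}$$
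So a subsequence of $(v_n)$ converges locally uniformly to a continuous map $v$, which also satisfies (8).

Fix a rectangle $\gamma$, and put $\sigma=\eta_n^{3/2}$. By (6), $\sigma\ge2^{-k_n}$ for large $n$. Subdivide $\gamma$ by points $y_0,\dots,y_m=y_0$, with mesh at most $\sigma$ and $m=O(1/\sigma)$. The $Z$-coordinate of $\varphi_n(y_i)^{-1}\varphi_n(y_{i+1})$ is $O(\sigma^2)$. When we sum these coordinates around the loop, the $Z$-coordinates of the points $\varphi_n(y_i)$ cancel. This leaves
$$\sum_i[\pi\varphi_n(y_i),\,\pi\varphi_n(y_{i+1})]=O(\sigma).$$

Now substitute $\pi\varphi_n=\mu_n\pi+\eta_nv_n$. The sum $\sum[\pi y_i,\pi y_{i+1}]$ vanishes, because $\pi(\gamma)$ lies in a translate of a commuting plane. By (9),
$$\sum_i[v_n(y_i),v_n(y_{i+1})]=\sum_i[v_n(y_i),\,v_n(y_{i+1})-v_n(y_i)]=O(\sigma^{-1/2}).$$
The mixed terms therefore satisfy
$$\mu_n\eta_n\sum_i[v_n(y_i),\,\pi y_{i+1}-\pi y_{i-1}]=O(\sigma)+O(\eta_n^2\sigma^{-1/2})=O(\eta_n^{5/4}).$$
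Divide by $\mu_n\eta_n$ and let $n\to\infty$. We obtain $\oint_\gamma[v,d\pi]=0$.

By 5.2, $v$ is a homothety. The first two conditions in (8) then force $v=0$, which contradicts the third.

**Step 3:** *Bounding the total drift.*

Let $b_n$ be a bad vertex nearest to $p_n$. These two vertices are joined by a geodesic that ascends vertically, runs along at most five horizontal edges, and then descends vertically. Indeed, all horizontal edges of a path can be moved to its highest level. A horizontal run of six or more edges can then be shortened by going one level higher.

Every vertex of this geodesic has level at least $j_n$. So every vertex other than $b_n$ is good and lies in $\Omega_n$. Let $p$ be such a vertex, of level $j$. No bad vertex is nearer to $p$ than $b_n$ is. A nearest vertex outside $\Omega_n$ is either bad or of level less than $j_n$. Hence
$$h(p)\ge\min\{\rho(p,b_n),\ j-j_n\}.$$
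The geodesic has at most six vertices on each level. So the sum of $2^{-h(p)/2}$ over these vertices $p$ is bounded by an absolute constant $C$. By (4),
$$\tfrac12<|\mu(b_n)-1|\le|\mu(p_n)-1|+4CM_n .$$
The right-hand side tends to zero, by Step 2. This contradiction proves the proposition, and with it Theorem D. □

**References**

[A] J. M. Alonso, *Combings of groups*, in Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. 23, Springer, 1992, 165–178.

[AFW] M. Aschenbrenner, S. Friedl and H. Wilton, *3-Manifold Groups*, European Math. Soc., 2015.

[B1] M. R. Bridson, *On the geometry of normal forms in discrete groups*, Proc. London Math. Soc. 67 (1993), 596–616.

[B2] M. R. Bridson, *Combings of semidirect products and 3-manifold groups*, Geom. Funct. Anal. 3 (1993), 263–278.

[B3] M. R. Bridson, *Fractional isoperimetric inequalities and subgroup distortion*, J. Amer. Math. Soc. 12 (1999), 1103–1118.

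[B4] M. R. Bridson, *Combings of groups and the grammar of reparameterization*, Comment. Math. Helv. 78 (2003), 752–771.

[BG] K. S. Brown and R. Geoghegan, *An infinite-dimensional torsion-free $FP_\infty$ group*, Invent. Math. 77 (1984), 367–381.

[CFP] J. W. Cannon, W. J. Floyd and W. R. Parry, *Introductory notes on Richard Thompson's groups*, Enseign. Math. 42 (1996), 215–256.

[EKP] Y. Eliashberg, S. S. Kim and L. Polterovich, *Geometry of contact transformations and domains: orderability versus squeezing*, Geom. Topol. 10 (2006), 1635–1747.

[E+] D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson and W. P. Thurston, *Word Processing in Groups*, Jones and Bartlett, 1992.

[Ge1] S. M. Gersten, *Bounded cocycles and combings of groups*, Internat. J. Algebra Comput. 2 (1992), 307–326.

[Ge2] S. M. Gersten, *Dehn functions and $l_1$-norms of finite presentations*, in Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. 23, Springer, 1992, 195–224.

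[GM] D. Groves and J. F. Manning, *Dehn filling in relatively hyperbolic groups*, Israel J. Math. 168 (2008), 317–429.

[Gu] V. S. Guba, *The Dehn function of Richard Thompson's group $F$ is quadratic*, Invent. Math. 163 (2006), 313–342.

[KMX] B. Kleiner, S. Müller and X. Xie, *Pansu pullback and rigidity of mappings between Carnot groups*, arXiv:2004.09271.

[Lo] A. Lorrain, *The Dehn function of Thompson's group $V$ is at most sextic*, arXiv:2608.03813.

[Ma] V. Magnani, *Differentiability and area formula on stratified Lie groups*, Houston J. Math. 27 (2001), 297–323.

[Pa] P. Pansu, *Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un*, Ann. of Math. 129 (1989), 1–60.

[Pi] C. Pittet, *Isoperimetric inequalities for homogeneous nilpotent groups*, in Geometric Group Theory (Columbus, OH, 1992), de Gruyter, 1995, 159–164.

[Vo] S. K. Vodopyanov, *Foundations of the theory of mappings with bounded distortion on Carnot groups*, Contemp. Math. 424 (2007), 303–344.

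[W] K. Whyte, *The large scale geometry of the higher Baumslag–Solitar groups*, Geom. Funct. Anal. 11 (2001), 1327–1343.
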